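\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dv}{div}

\title[Failure of Prandtl's expansion without forcing]
{Failure of Prandtl's boundary layer expansion for the unforced
Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Prandtl's boundary layer expansion can fail at leading order
for the $3$-dimensional Navier--Stokes equations with no external force. The
underlying Euler flow is the irrotational vortex between two cylinders at
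rest, whose Prandtl layer is an error function for all time. In the periodic
annulus, an initial perturbation of size $\exp(-c\nu^{-1/4})$ changes the
layer, and even its axial mean, by an amount comparable to the layer itself.
This holds in every $L^p$ and at any prescribed time. In the infinite annulus,
the expansion fails at every positive time for a residual set of smooth
axisymmetric data that do not depend on the viscosity. The proof uses a form
of the linearized no-slip problem in which Brownian paths are killed at the
wall and all weights are nonnegative.
\end{abstract}

\maketitle

\section{Introduction}\label{sIntro}

A viscous fluid that fills a container $D\subset\R^3$ with walls at rest, and
on which no body force acts, obeys
\begin{gather}
\del_t u+(u\cdot\nabla)u-\nu\Delta u+\nabla p=0,\qquad \dv u=0
  \quad\text{in }D,\label{eNS}\\
u=0\quad\text{on }\del D.\label{eNoSlip}
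\end{gather}
When $\nu=0$, only the normal velocity can be prescribed, and the Euler
solution $u^E$ slips along the wall. Prandtl \cite{Prandtl} proposed that the
slip is removed in a layer of thickness $\sqrt\nu$ which varies slowly along
the wall:
\begin{equation}\label{eAnsatz}
u(t,x)=u^E(t,x)+u^B\bigl(t,x',y/\sqrt\nu\bigr)+o(1)\qquad\text{as }\nu\to0 .
\end{equation}
Here $y$ is the distance to $\del D$ and $x'$ is the nearest boundary point.

The obstacle to proving \eqref{eAnsatz} is the vorticity created at the wall.
In the stochastic-Lagrangian representation of Constantin and Iyer \cite{CI},
it appears as a family of trajectories issued from $\del D$, whose weights
depend on the solution implicitly and nonlocally. The expansion
\eqref{eAnsatz} asserts that this feedback creates no small tangential scales
at leading order.

The assertion is true, for a short time, for analytic data \cite{SC} and for
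planar data whose vorticity vanishes near the wall \cite{Maekawa}. It is also
true for Gevrey perturbations of concave shear layers \cite{GMM}, and under
symmetries that make the problem linear \cite{LMNT}; see \cite{MM} for a
survey. In the other direction, Prandtl's equation is ill posed in Sobolev
spaces \cite{GD,GuoNguyen}. Grenier \cite{Grenier} showed that certain planar
layers amplify perturbations of size $\nu^N$ to size $\nu^{1/4}$. The result
closest to ours is due to Grenier and Nguyen \cite{GN}, who reached size one
in $L^\infty$ with the help of a body force of size $\nu^N$. In both
\cite{Grenier} and \cite{GN}, an unstable profile is placed in the
$\nu$-dependent initial data, and the instability is observed at times that
tend to zero.

These results leave open whether \eqref{eAnsatz} can fail for
\eqref{eNS}--\eqref{eNoSlip} as they stand, with no force and with a layer
produced by the fluid itself. This paper shows that it can. We treat a
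swirling fluid that is brought to rest by the walls of its container. Its
layer is known to physicists to be centrifugally unstable
\cite{Rayleigh,Taylor,ND}. We follow this instability, in exact solutions,
from an exponentially small amplitude to an amplitude of order one. To our
knowledge this gives the first unforced counterexample to \eqref{eAnsatz}. In
an infinite annulus it also gives the first one with a fixed smooth initial
datum, and such data turn out to be generic in the axisymmetric class.

\subsection{Plan of the paper}
Section~\ref{sLaminar} describes the laminar flow and its Prandtl layer.
Section~\ref{sResults} explains the mechanism and states the results
(Theorems \ref{tPeriodic} and~\ref{tGeneric}). Section~\ref{sLinear} treats
the linearized problem. Theorem~\ref{tPeriodic} is proved in
Section~\ref{sNonlinear}, and Theorem~\ref{tGeneric} in
Section~\ref{sGeneric}.

\section{The laminar flow between two cylinders}\label{sLaminar}

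In cylindrical coordinates $(r,\vartheta,z)$ let
\[
D=\{19/20<r<1,\ z\in Z\},\qquad Z=\T=\R/2\pi\mathbb Z\quad\text{or}\quad Z=\R,
\]
and put $y=1-r$. Primes denote $\del_y$ on functions of $(t,y)$. The norm and
inner product of $L^2(D)$ are written $\|\cdot\|$ and $(\cdot,\cdot)$. We
split an axisymmetric velocity as $u=v+r^{-1}\Gamma e_\vartheta$, where
$v=v_re_r+v_ze_z$. Then \eqref{eNS}--\eqref{eNoSlip} become
\begin{gather}
\del_tv+(v\cdot\nabla)v-\nu\Delta v+\nabla p=r^{-3}\Gamma^2e_r,
  \qquad\dv v=0,\label{eV}\\
\del_t\Gamma+v\cdot\nabla\Gamma-\nu\mathcal D\Gamma=0,\qquad
  \mathcal D=\del_r^2-r^{-1}\del_r+\del_z^2,\label{eGamma}
\end{gather}
with $v=0$ and $\Gamma=0$ on $\del D$. Note that
$(\mathcal Df,f)=-\|\nabla f\|^2$ for axisymmetric $f\in H^1_0(D)$.

The number $2\pi\Gamma$ is the circulation around a coaxial circle. Equation
\eqref{eGamma} is of the scalar type treated in \cite[Section~3.1]{CI}, with
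drift $v+2\nu r^{-1}e_r$. Thus $\Gamma$ is the average of its initial value
$\Gamma_0$ along backward random characteristics killed at the wall. We use
only the resulting maximum principle:
\begin{equation}\label{eMax}
0\le\Gamma\le\sup\Gamma_0\qquad\text{if }\Gamma_0\ge0 .
\end{equation}

The field $U=r^{-1}e_\vartheta$ is a steady irrotational Euler flow. The
viscous solution with initial datum $U$ is
$\bar u=r^{-1}\bar\Gamma(t,r)e_\vartheta$, where
$\del_t\bar\Gamma=\nu\mathcal D\bar\Gamma$ and $\bar\Gamma_0=1$. Its Prandtl
approximation is
\[
u^P=r^{-1}\Gamma^Pe_\vartheta,\qquad
\Gamma^P=\erf\Bigl(\frac{1-r}{h}\Bigr)+\erf\Bigl(\frac{r-19/20}{h}\Bigr)-1,
\qquad h=h(t)=2\sqrt{\nu t}.
\]

It is convenient to remove the inner wall. Fix a smooth function
$\varrho:[0,\infty)\to[0.9,1]$ that equals $1-y$ for $y\le1/20$ and is
constant for $y\ge1/10$. Let $g$ be the bounded solution of
\[
\del_tg=\nu(g''+g'/\varrho)\quad(y>0),\qquad g(t,0)=0,\qquad g(0,y)=1 .
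\]

\begin{lemma}\label{lLaminar}
We have $0\le g\le1$ and $g'\ge0$. Moreover, when $h$ is small,
\begin{align*}
|h^j\del_y^jg-\erf^{(j)}(y/h)|&\le Ch&&(j=0,1,2,\ y\ge0),\\
|\del_y^j(\bar\Gamma-g)|&\le Ce^{-c/h^2}&&(j=0,1,\ 0\le y\le1/40),\\
h^j|\del_y^j(\bar\Gamma-\Gamma^P)|&\le Ch&&(j=0,1,\ 0\le y\le1/20).
\end{align*}
\end{lemma}

\begin{proof}
The number $g(t,y)$ is the probability that the diffusion with generator
$\nu(\del_y^2+\varrho^{-1}\del_y)$, started at $y$, stays positive up to time
$t$. Paths driven by the same noise remain ordered, so $g'\ge0$. The drift
moves a path by an amount between $0$ and $h^2$. Hence
$\erf(y/h)\le g\le\erf(y/h+h)$. Measure time in units of $t$ and length in
units of $h$. Then $g-\erf(y/h)$ solves a heat equation whose drift and source
are $O(h)$, and local Schauder estimates give the first bound.

The difference $g-\bar\Gamma$ is at most the probability of reaching the inner
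wall, which is $O(e^{-c/h^2})$ for $y\le1/30$. Local estimates then give the
second bound. The same argument applies at the inner wall and gives the third.
\end{proof}

Since $D$ avoids the axis, axisymmetric fields satisfy Ladyzhenskaya's
two-dimensional inequality. Also $\nabla\bar u\in L^1_{\rm loc}([0,\infty);
L^\infty)$ by Lemma~\ref{lLaminar}. The classical two-dimensional theory
\cite{Lady} therefore applies to $u-\bar u$. Let $u_0-U\in L^2(D)$ be
axisymmetric, divergence free and tangent to $\del D$. Then there is a unique
axisymmetric solution with $u-\bar u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0)$
for all $T$. It is smooth for $t>0$, and $u-\bar u\in C([0,T];L^2)$ depends
continuously on $u_0-U\in L^2$. All solutions below are of this kind.

\section{The failure of the expansion}\label{sResults}

\subsection{The mechanism}
Near the outer wall the circulation decreases outward, so the flow is unstable
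by Rayleigh's criterion. The local growth rate is close to
\[
(2\bar\Gamma\bar\Gamma')^{1/2}\approx
\sigma\,\bigl(2\erf(y/h)\,e^{-y^2/h^2}\bigr)^{1/2},\qquad
\sigma=\sigma(t)=(\pi\nu t)^{-1/4},
\]
and its maximum is about $0.92\sigma$. In unit time a perturbation can thus be
amplified by $\exp(c\nu^{-1/4})$.

There are two difficulties. First, an error of any algebraic order in $\nu$ is
amplified just as much, and we have no force with which to cancel it. We need
the exact linear solution, on a layer that starts with zero thickness. We
control it by positivity. Second, the growing wave has a thin viscous sublayer
of its own, which may become unstable before the wave reaches size one. We do
not describe this sublayer. Instead we replace it by a corrector of the type
introduced by Kato \cite{Kato}. The cost in energy is cubic in the amplitude,
as in the layer separation bound of Vasseur and Yang \cite{VY}. We can afford
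it because the energy method bounds the growth rate of errors by $1.2\sigma$,
which is less than $3/2$ times the growth rate of the wave. Comparisons of
this kind go back to \cite{GS,Grenier}.

\subsection{Main results}
Fix a nonzero $\varphi\in C_c^\infty((1,2))$ with $0\le\varphi\le1$. Write
$f^{[\ell]}(x)=f(x+\ell e_z)$. When $Z=\T$, let $\langle f\rangle$ be the mean
of $f$ in $z$.

\begin{theorem}\label{tPeriodic}
Let $Z=\T$. There are constants $c,C>0$ with the following property. Let
$t_*>0$, let $\nu$ be sufficiently small, and put $h_*=2\sqrt{\nu t_*}$. There
are an integer $k$ with $c\le kh_*\le C$ and a number
\[
0<\lambda\le\exp\bigl(-\tfrac45\,t_*^{3/4}\nu^{-1/4}\bigr)
\]
such that the solution of \eqref{eNS}--\eqref{eNoSlip} with initial datum
\[
u_0=U+\lambda\,r^{-1/2}\varphi(y/h_*)\cos(kz)\,e_\vartheta
\]
satisfies, at time $t_*$ and for every $p\in[1,\infty]$,
\begin{gather}
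\|u-u^{[\pi/k]}\|_{L^p(D)}\ge c\,h_*^{1/p},\label{eOsc}\\
\|u-u^P\|_{L^p(D)}\ge\|\langle u\rangle-u^P\|_{L^p(D)}\ge c\,h_*^{1/p}.
\label{eMean}
\end{gather}
\end{theorem}

For $Z=\R$, let $X$ be the Fr\'echet space of axisymmetric divergence free
fields that are tangent to $\del D$ and belong to $H^j(D)$ for every $j$.

\begin{theorem}\label{tGeneric}
Let $Z=\R$. There are $c>0$ and a dense $G_\delta$ set $\mathcal G\subset X$
with the following property. If $u_0-U\in\mathcal G$, there is a sequence
$\nu_n\to0$ such that the solutions $u_n$ of \eqref{eNS}--\eqref{eNoSlip} with
viscosity $\nu_n$ and initial datum $u_0$ satisfy
\begin{equation}\label{eGeneric}
\|u_n(t)-u_n^{[\ell]}(t)\|_{L^\infty(D)}>c,\qquad
\|u_n(t)-u_n^{[\ell]}(t)\|_{L^2(D)}>n
\end{equation}
for every $t\in[1/n,n]$, with some $\ell=\ell(n,t)\in(0,2\sqrt{\nu_nt})$.
\end{theorem}

\begin{remark}[Size of the failure]
The Prandtl corrector $u^P-U$ has $L^p$ norm of order $h_*^{1/p}$. So
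\eqref{eMean} says that the remainder in \eqref{eAnsatz} is as large as the
layer, even after averaging along the wall. Meanwhile $u_0-U$ is smaller than
every power of $\nu$ in every $C^j$.
\end{remark}

\begin{remark}[No other profile works]
Let $u^{\rm app}_\nu(t)$ be any family that is uniformly equicontinuous in
$z$. An example is an Euler field plus finitely many layers, of any
thicknesses, whose profiles are uniformly continuous in $z$. Then
\eqref{eGeneric} gives
$\liminf_n\|u_n(t)-u^{\rm app}_{\nu_n}(t)\|_{L^\infty}\ge c/2$ for every
$t>0$. It does not matter which equations the profiles solve.
\end{remark}

\begin{remark}[Optimality]
The power $\nu^{-1/4}$ in the bound on $\lambda$ is sharp. The proof of
Lemma~\ref{lEnergy}, with $\bar u$ as the comparison flow, shows that data of
the above form with $\lambda\le\exp(-2t_*^{3/4}\nu^{-1/4})$ give solutions
that stay exponentially close to $\bar u$ in $L^2$ up to time $t_*$.
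\end{remark}

\begin{remark}[What is not proved]
We do not settle the $L^2$ inviscid limit problem of \cite{Kato}. The
solutions in Theorem~\ref{tPeriodic} do converge to $U$ in $L^2$ on $[0,t_*]$.
The divergence of the second norm in \eqref{eGeneric} is possible because $U$
has infinite energy when $Z=\R$. The proof of Theorem~\ref{tGeneric} locates
the failure at points that escape to infinity as $n\to\infty$, and it does not
produce a fixed datum in a compact domain. Finally, the mechanism needs three
dimensions and a concave wall.
\end{remark}

\section{A positive formulation of the linearized problem}\label{sLinear}

In this section and the next, $T\ge1$ is fixed, $t_*\in[1/T,T]$ and
$0<t\le t_*$. A subscript $*$ denotes a value at $t_*$. The constants $c,C$ do
not depend on $T$, $t_*$ or $\nu$, and $\nu$ is small in terms of $T$. Set
\[
\Sigma(t)=\int_0^t\sigma=\tfrac43t\sigma(t),\qquad
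\delta=(2\nu/\sigma_*)^{1/2},\qquad \eps=\delta/h_* .
\]
The function $\sigma$ decreases, and $\sigma^2h=2/\sqrt\pi$. For fixed $T$, the
numbers $h_*$, $\Sigma_*$ and $\eps$ are of order $\nu^{1/2}$, $\nu^{-1/4}$
and $\nu^{1/8}$. We consider real wave numbers $k$ with
\[
K\le kh_*\le2K,\qquad K=40K_0,
\]
where $K_0\ge1$ is an absolute constant chosen in Lemma~\ref{lGrowth}.

\subsection{Reduction to killed heat flows}
For functions $w,\theta$ of $y$, define
\[
V_k[w]=r^{-1/2}w\cos(kz)\,e_r-\frac{\del_r(r^{1/2}w)}{kr}\sin(kz)\,e_z,\qquad
G_k[\theta]=r^{1/2}\theta\cos(kz).
\]
Let $L=\del_y^2-Q$ with $Q=k^2+3/(4\varrho^2)$. A computation shows that in
$D$
\[
\dv V_k[w]=0,\qquad\Delta V_k[w]=V_k[Lw],\qquad
\mathcal DG_k[\theta]=G_k[L\theta],
\]
and that
\begin{equation}\label{ePressure}
V_k[W]-r^{-1/2}f\cos(kz)\,e_r
=\nabla\Bigl(\frac{\del_r(r^{1/2}W)}{k^2r}\cos(kz)\Bigr)
\qquad\text{if }LW=-k^2f .
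\end{equation}
Linearize \eqref{eV}--\eqref{eGamma} at $(0,\bar\Gamma)$, take the
perturbation $(V_k[w],G_k[\theta])$, and replace $\bar\Gamma$ by $g$. This
gives
\begin{equation}\label{eFourth}
L(\del_t-\nu L)w=-k^2\alpha\theta,\qquad(\del_t-\nu L)\theta=\beta w,\qquad
\alpha=2g/\varrho^2,\quad\beta=g'/\varrho,
\end{equation}
which we consider for all $y>0$, with $w=w'=\theta=0$ at $y=0$. By
Lemma~\ref{lLaminar},
\begin{equation}\label{eCoeff}
0\le\alpha\le3,\qquad0\le\beta\le2\sigma^2,\qquad
\varrho\beta=\sigma^2\bigl(e^{-y^2/h^2}+O(h)\bigr),\qquad
|\alpha'|+\sigma^{-2}|\beta'|\le C/h .
\end{equation}

The equation for $w$ has order four. We factor it, following the idea of
Ukai's formula for the half-space \cite{Ukai}. Let $m$ solve $m'=m^2-Q$, with
$m=\sqrt Q$ for $y\ge1/10$. Since $k^2\le Q\le k^2+1$, the interval
$[k,\sqrt{k^2+1}]$ is invariant as $y$ decreases. Hence
$k\le m\le\kappa:=k+1$ and $|m'|\le1$. We have
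\[
L=(\del_y-m)(\del_y+m),\qquad
\tilde L:=(\del_y+m)(\del_y-m)=\del_y^2-\tilde Q,
\]
where $\tilde Q=2m^2-Q\in[k^2-1,k^2+2]$ and $|\tilde Q'|\le Ck$. Define
\[
P_-f(y)=k\int_0^ye^{-\int_x^ym}f(x)\,dx,\qquad
P_+f(y)=k\int_y^\infty e^{-\int_y^xm}f(x)\,dx .
\]
Then $(\del_y+m)P_-f=kf$ and $(\del_y-m)P_+f=-kf$. Consider the system
\begin{equation}\label{eSystem}
(\del_t-\nu\tilde L)q=P_+(\alpha\theta),\qquad
(\del_t-\nu L)\theta=\beta w,\qquad w=P_-q,\qquad q=\theta=0\text{ at }y=0 .
\end{equation}
Its solutions have $w=w'=0$ at $y=0$. Since $(\del_y+m)L=\tilde L(\del_y+m)$,
they also satisfy
\begin{equation}\label{eW}
(\del_t-\nu L)w=P_-P_+(\alpha\theta)-\nu kq'(t,0)\,e^{-\int_0^ym}.
\end{equation}
Applying $L$ to \eqref{eW} gives \eqref{eFourth}.

The vorticity has unknown boundary values, but $q$ vanishes at the wall. Both
semigroups in \eqref{eSystem} are averages over Brownian paths killed at
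$y=0$, and both coupling terms have nonnegative kernels.

We take the initial data $q=0$ and $\theta=\lambda\varphi(y/h_*)$, with
$\lambda>0$. Let $\|f\|_k=\sup_{y\ge0}e^{ky/2}|f(y)|$. In this norm
$\|P_+\|\le1$ and $\|P_-\|\le2$. Both semigroups are contractions, because
$e^{-ky/2}$ is a supersolution. So Duhamel's formula gives
\begin{equation}\label{eDuhamel}
\sigma(t)\|q(t)\|_k\le3\int_0^t\sigma\|\theta\|_k,\qquad
\|\theta(t)\|_k\le C\lambda+4\int_0^t\sigma^2\|q\|_k .
\end{equation}
The same bounds show that Picard iteration converges. The solution is
nonnegative, smooth for $t>0$ and continuous in $k$, and
\begin{equation}\label{eCrude}
N(t):=\|\theta\|_k+\sigma\|q\|_k\le C\lambda e^{4\Sigma(t)} .
\end{equation}

\begin{proposition}\label{pLinear}
Let $M(t)=\exp\bigl(-0.85(\Sigma_*-\Sigma(t))\bigr)$ and
$q^0(t)=\int_0^tP_+(\alpha\theta)\,ds$. There is a choice
$\lambda=\lambda_k\le Ce^{-0.876\Sigma_*}$, continuous in $k$, for which
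\begin{gather}
\|\theta\|_k+\sigma\|q\|_k+h_*\|\theta'\|_k\le CM,\label{eUpper}\\
|q'|\le C\sigma_*^{-1}M\bigl(ke^{-ky/2}+\delta^{-1}e^{-y/\delta}\bigr),
\label{eSublayer}\\
\|\del_y^jq^0\|_k\le C\sigma_*^{-1}k^jM\quad(j\le2),\qquad
|q^0-q|\le C\sigma_*^{-1}M\bigl(e^{-y/\delta}+\eps^2e^{-ky/2}\bigr).
\label{eInviscid}
\end{gather}
Moreover, with $\tau=c/\sigma_*$,
\begin{equation}\label{eLower}
\theta\ge c,\quad\sigma_*w\ge c\qquad
\text{for }t_*-\tau\le t\le t_*,\quad h_*\le y\le2h_* .
\end{equation}
\end{proposition}

We first find a local average that grows. We then show that it controls the
whole solution.

\subsection{A growing average}
Let $\chi(Y)=\cos(50\pi(Y-0.6))$ for $0.59\le Y\le0.61$, and $\chi=0$
elsewhere. Put
\[
\zeta(t,y)=\chi(y/h)^2,\qquad
\xi(t,y)=\kappa\int_{-\infty}^ye^{-\kappa(y-x)}\zeta(t,x)\,dx ,
\]
and
\[
F_1=\frac1{h_*}\int\zeta q\,dy,\qquad F_2=\frac1{h_*}\int\xi\theta\,dy,\qquad
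S=\frac1{h_*}\int\xi\beta w\,dy,\qquad F=F_2+\tfrac34\sigma F_1 .
\]
Let $t_0=t_*/1600$. Then $\Sigma(t_0)\le\Sigma_*/250$. On $[t_0,t_*]$ we have
$h\ge h_*/40$ and $K_0\le\kappa h\le3K$. In particular
\begin{equation}\label{eXi}
\xi\ge c\qquad\text{for }t_0\le t\le t_*,\quad0.61h\le y\le4h .
\end{equation}

\begin{lemma}\label{lGrowth}
If $K_0$ is large enough, then on $[t_0,t_*]$
\begin{equation}\label{eODE}
\dot F_1\ge1.18F_2-\frac CtF_1,\qquad\dot F_2\ge S-\frac CtF_2,\qquad
S\ge0.67\sigma^2F_1 .
\end{equation}
Consequently $\dot F\ge0.88\sigma F$ there. Also $F(t_0)\ge c\lambda$.
\end{lemma}

\begin{proof}
The function $\zeta$ is $C^{1,1}$. With $Y=y/h$ and $C_0=2(50\pi)^2$, it
satisfies $\zeta''\ge-C_0h^{-2}\zeta$ and, on its support,
\[
4t(\del_t+\nu\del_y^2)\zeta=2\chi_Y^2+2\chi\chi_{YY}-4Y\chi\chi_Y
\ge-(C_0+1)\zeta .
\]
The last inequality passes to $\xi$, which is the convolution of $\zeta$ with
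a nonnegative kernel independent of time. Both functions vanish near $y=0$,
and $\nu Q,\nu\tilde Q\le C/t$. Integrating \eqref{eSystem} by parts gives the
second inequality in \eqref{eODE}. It also gives the first, because
\[
\int\zeta P_+(\alpha\theta)\,dy\ge\frac k\kappa\int\xi\alpha\theta\,dy
\]
and $\alpha\ge2\erf(0.59)-Ch\ge1.19$ on the support of $\xi$.

For the third inequality, note that $\beta\ge0.68\sigma^2$ for $y\le0.62h$.
By Fubini's theorem,
\[
h_*S\ge0.68\sigma^2\,\frac k\kappa\int_0^{0.61h}q(y)
\Bigl(\kappa\int_y^{0.62h}e^{-\kappa(x-y)}\xi(x)\,dx\Bigr)dy .
\]
For $x\ge0.61h$ the inner integrand is a multiple of $e^{-2\kappa x}$. So the
bracket is at least $1-e^{-\kappa h/50}$ times
\[
\kappa\int_y^\infty e^{-\kappa(x-y)}\xi(x)\,dx
=\kappa^2(\kappa^2-\del_y^2)^{-1}\zeta\ge\frac{\zeta}{1+C_0(\kappa h)^{-2}} .
\]
Here the inverse is taken on the whole line. We used its positivity and the
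bound $(\kappa^2-\del_y^2)\zeta\le(\kappa^2+C_0h^{-2})\zeta$. Now fix $K_0$ so
that $0.68(1-e^{-K_0/50})>0.675(1+C_0K_0^{-2})$. This proves \eqref{eODE}.

It follows that $\dot F\ge(0.885\sigma-C/t)F$. This is at least $0.88\sigma F$
since $t\sigma\to\infty$ uniformly on $[t_0,t_*]$.

Finally, $\theta(t_0)$ is at least $e^{-\nu(k^2+1)t_0}$ times the Dirichlet
heat evolution of $\theta(0)$. Since $\nu t_0$ is a fixed multiple of $h_*^2$,
this gives $\theta(t_0)\ge c\lambda$ on $[h(t_0),2h(t_0)]$. Now use
\eqref{eXi}.
\end{proof}

We choose $\lambda=\lambda_k$ so that $F(t_*)=1$. Lemma~\ref{lGrowth} gives
$\lambda_k\le Ce^{-0.876\Sigma_*}$. Together with \eqref{eCrude}, it also
gives
\begin{equation}\label{eEarly}
F\le M\quad\text{on }[t_0,t_*],\qquad
N\le Ce^{-0.01\Sigma_*}M(0)\quad\text{on }(0,t_0].
\end{equation}
We shall often use $\dot M=0.85\sigma M$.

\subsection{Pointwise bounds}
The next lemma is a Harnack inequality for \eqref{eSystem}.

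\begin{lemma}\label{lHarnack}
We have $N\le CM$ and $\int_0^t\sigma N/h\le CM(t)/h_*$ on $(0,t_*]$.
\end{lemma}

\begin{proof}
Let $B=\sup_{t\le t_*}\|\theta\|_k/M$, which is finite. By \eqref{eDuhamel},
$\sigma\|q\|_k\le4BM$. Let $t\ge t_0$. For $y\ge3h$ we have
$\beta\le\sigma^2/100$, and so $e^{ky/2}\beta w\le0.08\sigma BM$.

Since $q\ge0$, the function $e^{\kappa y}w$ is nondecreasing. Hence
$\sup_{[0,3h]}w\le C\inf_{[3h,4h]}w$. On $[3h,4h]$ we have
$\xi\beta\ge c\sigma^2$, by \eqref{eCoeff} and \eqref{eXi}. Therefore
$e^{ky/2}\beta w\le CS$ for $y\le3h$, and altogether
\[
\|\beta w\|_k\le0.08\sigma BM+CS .
\]
By \eqref{eODE} and \eqref{eEarly},
$\int_{t_0}^tS\le F_2(t)+\int_{t_0}^t\sigma F_2\le CM(t)$. Duhamel's formula
from time $t_0$ now gives $\|\theta(t)\|_k\le(C+0.1B)M(t)$. By \eqref{eEarly}
this also holds for $t\le t_0$. Thus $B\le C$, and $N\le CM$.

In the integral, the times after $t_0$ contribute at most $CM(t)/h_*$. The
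earlier times contribute less, by \eqref{eEarly} and the bound
$\int_0^{t_0}\sigma/h\le C\Sigma_*/h_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pLinear}]
The equation for $\theta$ gives $\theta''(t,0)=0$. So $\theta'$ solves the
Neumann problem
\[
(\del_t-\nu L)\theta'=(\beta w)'-\nu Q'\theta .
\]
By \eqref{eCoeff} and $w'=kq-mw$, the right side has norm at most
$C\sigma N/h$ in $\|\cdot\|_k$. The function $e^{-ky/2}$ is a supersolution of
this problem too. Lemma~\ref{lHarnack} therefore gives \eqref{eUpper}.

Since $\nu/\delta^2=\sigma_*/2$, the operator $\mathcal H=\del_t-\nu\tilde L$
satisfies
\[
\mathcal H\bigl(M(1-e^{-y/\delta})\bigr)\ge\tfrac12\sigma_*M,\qquad
\mathcal H(Me^{-y/\delta})\ge0,\qquad
\mathcal H(Me^{-ky/2})\ge\tfrac12\sigma_*Me^{-ky/2}.
\]
The first barrier gives $0\le q\le C\sigma_*^{-1}M(1-e^{-y/\delta})$, and so
$0\le q'(t,0)\le CM/(\sigma_*\delta)$. Differentiating the equation for $q$
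gives $\|\mathcal Hq'\|_k\le CkM$. The other two barriers then yield
\eqref{eSublayer}.

Next, $\|\del_y^jP_+f\|_k\le Ck^j\|f\|_k$ for $j\le1$, and
$\|\del_y^2P_+f\|_k\le Ck^2\|f\|_k+k\|f'\|_k$. We have
$\|(\alpha\theta)'\|_k\le C(N/h+M/h_*)$, so Lemma~\ref{lHarnack} gives the
bounds on $\del_y^jq^0$. The difference $q^0-q$ vanishes initially, is at most
$CM/\sigma_*$ at $y=0$, and satisfies
\[
\|\mathcal H(q^0-q)\|_k=\nu\|\tilde Lq^0\|_k\le C\nu k^2M/\sigma_*\le C\eps^2M .
\]
The same two barriers complete the proof of \eqref{eInviscid}.

It remains to prove \eqref{eLower}. Computing $\dot F$ as in
Lemma~\ref{lGrowth} and using \eqref{eUpper}, we find $|\dot F|\le C\sigma$ on
$[t_0,t_*]$. Hence $F\ge1/2$ on $[t_*-3\tau,t_*]$ for a suitable
$\tau=c/\sigma_*$. There \eqref{eODE} gives $\dot F_1\ge\frac12-\sigma F_1$, so
$\sigma_*F_1\ge c$ on $[t_*-2\tau,t_*]$. For $y\ge0.61h$ we have
$w(y)\ge ke^{-\kappa y}h_*F_1$. Thus, at these times,
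\[
\sigma_*w\ge c,\qquad\beta w\ge c\sigma_*\qquad\text{for }0.7h_*\le y\le3h_* .
\]
Apply Duhamel's formula for $\theta$ over a time interval of length $\tau$.
Since $\nu\tau=o(h_*^2)$, it gives $\theta\ge c$ in the stated region.
\end{proof}

\section{The no-slip condition at finite amplitude}\label{sNonlinear}

We treat $Z=\T$ and $Z=\R$ together. Let $k_0=\lceil K/h_*\rceil$. If $Z=\T$,
let $\mu$ be the unit mass at $k_0$. If $Z=\R$, let $d\mu=\psi(k-k_0)\,dk$,
where $\psi\in C_c^\infty((0,1))$ is a fixed probability density. For each $k$
in the support of $\mu$, let $q,w,\theta,q^0$ be given by
Proposition~\ref{pLinear}.

Let $a,b\in(0,1)$ be small absolute constants. We choose $b$ first and $a$
last. Until $a$ is fixed, the constants $c,C$ do not depend on it, while the
smallness of $\nu$ may. Let $(v,\Gamma)$ solve \eqref{eV}--\eqref{eGamma} with
\begin{equation}\label{eData}
v_0=0,\qquad
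\Gamma_0=1+a\,r^{1/2}\varphi(y/h_*)\int\lambda_k\cos(kz)\,d\mu(k).
\end{equation}

\subsection{The comparison flow}
Put $A(t)=aM(t)$, and define $t_1$ by $A(t_1)=b\eps$. For small $\nu$ we have
$t_*/2<t_1<t_*$. Up to time $t_1$ we use the exact linear solution. After that
we replace its sublayer by one that becomes thinner as $A$ grows:
\[
d=\delta\min\Bigl(1,\frac{b\eps}A\Bigr),\qquad
\tilde q=\begin{cases}q,&t<t_1,\\ q^0-q^0(t,0)e^{-y/d},&t\ge t_1.\end{cases}
\]
Let $\eta(y)$ be a smooth cutoff, equal to $1$ for $y\le1/80$ and to $0$ for
$y\ge1/40$. Define
\[
\tilde v=a\int V_k[\eta P_-\tilde q]\,d\mu,\qquad
\tilde\gamma=a\int G_k[\eta\theta]\,d\mu,\qquad
\tilde\Gamma=\bar\Gamma+\tilde\gamma .
\]
The field $\tilde v$ is divergence free. Both $\tilde v$ and $\tilde\Gamma$
vanish on $\del D$, and their initial values are \eqref{eData}.

For fixed $(t,y)$ write $[f]=\|f\|_{L^2(Z)}+\|f\|_{L^\infty(Z)}$. Since
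$(P_-f)'=kf-mP_-f$, we have
\[
|V_k[\eta P_-f]|\le C(|f|+|P_-f|),\qquad
|\nabla V_k[\eta P_-f]|\le C(|f'|+k|f|+k|P_-f|).
\]
Proposition~\ref{pLinear} and Plancherel's theorem give, with $C$ independent
of $b$,
\begin{gather}
\sigma[\tilde v]+\sigma h_*[\del_z\tilde v]+[\tilde\gamma]
+h_*[\nabla\tilde\gamma]\le CAe^{-y/h_*},\qquad
\sigma[\tilde v_r]\le CA\,y/h_*,\label{eSize}\\
[\nabla\tilde v]\le C\sigma_*^{-1}A
\bigl(h_*^{-1}e^{-y/h_*}+d^{-1}e^{-y/d}\bigr).\label{eGrad}
\end{gather}
For $\hat v\in H^1_0(D)$ we have $|\hat v|^2\le y\int|\del_y\hat v|^2dy$, and
so $\int_Dd^{-1}e^{-y/d}|\hat v|^2\le Cd\|\nabla\hat v\|^2$. Also
$Ad/\sigma_*\le b\eps\delta/\sigma_*=\sqrt\pi\,b\nu$. We can therefore fix $b$
so small that
\begin{equation}\label{eHardy}
\bigl|\bigl((\hat v\cdot\nabla)\tilde v,\hat v\bigr)\bigr|
\le C\sigma A\|\hat v\|^2+\tfrac12\nu\|\nabla\hat v\|^2 .
\end{equation}
For $t\ge t_1$ we have $d\le\delta=\eps h_*\le CAh_*$. Hence
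\eqref{eInviscid} gives
\begin{equation}\label{eSwitch}
a\sigma\|\tilde q-q\|_{L^2(0,\infty)}\le CA^{3/2}h_*^{1/2}.
\end{equation}
We note also that $P_-$ has norm at most one on $L^2(0,\infty)$.

\begin{lemma}\label{lResidual}
For $t\ne t_1$,
\begin{gather*}
\del_t\tilde v+(\tilde v\cdot\nabla)\tilde v-\nu\Delta\tilde v+\nabla\tilde p
=r^{-3}\tilde\Gamma^2e_r+f_1+\nu\dv H,\\
\del_t\tilde\Gamma+\tilde v\cdot\nabla\tilde\Gamma-\nu\mathcal D\tilde\Gamma
=\sigma f_2,
\end{gather*}
where $\|f_1\|^2+\|f_2\|^2+\nu\sigma\|H\|^2\le CA^3h_*$.
\end{lemma}

\begin{proof}
The term $r^{-3}\bar\Gamma^2e_r$ is a gradient. We estimate the quadratic
terms using \eqref{eSize} and \eqref{eGrad}. In $\tilde v_r\del_r\tilde v$ the
factor $y$ compensates for $d^{-1}e^{-y/d}$. Since $\sigma_*^2h_*$ is a
constant, we obtain
\[
\|(\tilde v\cdot\nabla)\tilde v\|+\|\tilde\gamma^2\|
+\sigma^{-1}\|\tilde v\cdot\nabla\tilde\gamma\|\le CA^2h_*^{1/2}.
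\]

Consider the linear terms for $t<t_1$, and take $H=0$. Use \eqref{eFourth},
and apply \eqref{ePressure} to the function $W$ in \eqref{eW}, multiplying the
pressure by $\eta$. Two kinds of error remain. Replacing $g$ by $\bar\Gamma$
costs $O(e^{-c/h_*^2})$, by Lemma~\ref{lLaminar}. The terms with a derivative
on $\eta$ are supported in $y\ge1/80$ and involve only
$w,w',w'',\theta,\theta',W,W'$. By Proposition~\ref{pLinear}, these are bounded
by a power of $\nu^{-1}$ times $e^{-ky/2}$. So both kinds of error are
$O(e^{-c/h_*})$ in $L^2$. They are admissible because $A\ge ae^{-\Sigma_*}$ and
$\Sigma_*=O(h_*^{-1/2})$ for fixed $T$.

For $t>t_1$, take $H=-\nabla\tilde v$. By \eqref{eGrad},
\[
\nu\sigma\|H\|^2\le\frac{C\nu A^2}{\sigma_*d}
=\frac{C\nu A^3h_*}{b\,\sigma_*\delta^2}\le CA^3h_* .
\]
Apply \eqref{ePressure} to $W=\del_tP_-q^0=P_-P_+(\alpha\theta)$. Apart from
exponentially small errors as above, the remaining linear term in $f_1$ is
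\[
-a\int V_k\bigl[\eta P_-\del_t\bigl(q^0(t,0)e^{-y/d}\bigr)\bigr]\,d\mu .
\]
Since $|\dot d|\le\sigma d$, the time derivative is at most
$CM(1+y/d)e^{-y/d}$. So this term has norm at most
$CAd^{1/2}\le CA^{3/2}h_*^{1/2}$. The remaining linear term in $\sigma f_2$ is
$a\int G_k[\eta\beta P_-(q-\tilde q)]\,d\mu$. It is controlled by
\eqref{eCoeff} and \eqref{eSwitch}.
\end{proof}

\subsection{The energy estimate}
Let $\hat v=v-\tilde v$ and $\hat\gamma=\Gamma-\tilde\Gamma$.

\begin{lemma}\label{lEnergy}
If $a$ is small enough, then
$E:=\sigma^2\|\hat v\|^2+\|\hat\gamma\|^2\le CA^3h_*$ on $(0,t_*]$.
\end{lemma}

\begin{proof}
Subtract the equations of Lemma~\ref{lResidual} from
\eqref{eV}--\eqref{eGamma}, and test with $\sigma^2\hat v$ and $\hat\gamma$.
Since $\sigma$ decreases, for $t\ne t_1$ we get
\begin{align*}
\tfrac12\dot E+\nu\sigma^2\|\nabla\hat v\|^2
\le{}&\sigma^2(\Theta\hat\gamma,\hat v_r)
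-\sigma^2\bigl((\hat v\cdot\nabla)\tilde v,\hat v\bigr)
-(\hat v\cdot\nabla\tilde\gamma,\hat\gamma)\\
&+\sigma(\|f_1\|+\|f_2\|)E^{1/2}+\nu\sigma^2\|H\|\|\nabla\hat v\|,
\end{align*}
where
\[
\Theta=r^{-3}(\Gamma+\tilde\Gamma)+\sigma^{-2}\bar\Gamma' .
\]
By \eqref{eMax}, $0\le\Gamma\le1+o(1)$. By \eqref{eSize},
$\tilde\Gamma=\bar\Gamma+O(a)$. We now use Lemma~\ref{lLaminar}, ignoring
errors of size $O(a)+o(1)$. For $y\le\sqrt h$ we have $r=1+o(1)$, and
\[
0\le\Theta\le\max_{Y\ge0}\bigl(1+\erf Y+e^{-Y^2}\bigr)<2.31,
\]
the maximum being attained at $Y=\pi^{-1/2}$. For $y\ge\sqrt h$ the term
$\sigma^{-2}\bar\Gamma'$ lies in $[-1,0]$, so
$-1\le\Theta\le2(20/19)^3<2.335$. Thus $|\Theta|\le2.34+Ca$, and
\[
\sigma^2|(\Theta\hat\gamma,\hat v_r)|\le(1.17+Ca)\sigma E .
\]
The second term is bounded by \eqref{eHardy}. The third is at most
$Ca\sigma E$, since $|\nabla\tilde\gamma|\le Ca\sigma^2$. Young's inequality
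and Lemma~\ref{lResidual} give, for small $a$,
\begin{equation}\label{eGronwall}
\dot E\le2.4\,\sigma E+C\sigma A^3h_* .
\end{equation}

For fixed $\nu$, both $\|v\|$ and $\|\tilde v\|$ are $O(t)$ as $t\to0$, because
they start from zero and are driven by bounded sources. Hence $E(0+)=0$. At
$t_1$, the quantity $E^{1/2}$ jumps by at most $CA^{3/2}h_*^{1/2}$, by
\eqref{eSwitch}. Finally, $A^3$ grows at the rate $2.55\sigma$, which exceeds
$2.4\sigma$. Integrating \eqref{eGronwall} gives the claim.
\end{proof}

Let $\ell=\pi/k_0$, so that $\ell<h_*/2$, and let
\[
\Xi=h_*^{-1}\varphi(y/h_*)\int\cos(kz)\,d\mu(k).
\]
The last integral is bounded in $L^1(Z)\cap L^\infty(Z)$. So, with $p'$ the
exponent conjugate to $p$,
\begin{equation}\label{eXiNorm}
\|\Xi\|_{L^{p'}(D)}\le Ch_*^{-1/p}.
\end{equation}
On the support of $\mu$ we have $\cos(k\ell)\le0$. Hence Plancherel's theorem
and \eqref{eLower} give $(\tilde\gamma-\tilde\gamma^{[\ell]},\Xi)\ge ca$ for
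$t_*-\tau\le t\le t_*$. By Lemma~\ref{lEnergy}, the contribution of
$\hat\gamma$ is at most $Ca^{3/2}$. So for small $a$,
\begin{equation}\label{eTest}
(\Gamma-\Gamma^{[\ell]},\Xi)\ge ca\qquad\text{for }t_*-\tau\le t\le t_* .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{tPeriodic}]
Take $k=k_0$ and $\lambda=a\lambda_k$. The bound on $\lambda$ follows from
Proposition~\ref{pLinear}, since $\Sigma_*\ge t_*^{3/4}\nu^{-1/4}$. Once $a$ is
fixed, \eqref{eOsc} follows from \eqref{eXiNorm} and \eqref{eTest}.

For \eqref{eMean} we measure the angular momentum carried by the wave. Let
$R\ge2$. Choose a smooth function $\Upsilon(Y)$ that increases from $0$ to $1$
on $[1,2]$, decreases back to $0$ on $[R,R+1]$, and is locally constant
elsewhere. We take its derivatives bounded independently of $R$, and evaluate
it at $Y=y/h_*$. Let $\gamma=\Gamma-\bar\Gamma$, so that
$\|\gamma\|\le CAh_*^{1/2}$. Incompressibility gives $\langle v_r\rangle=0$.
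Hence \eqref{eGamma} yields
\[
\frac d{dt}(\gamma,\Upsilon)
=-\frac1{h_*}\int_D\gamma v_r\Upsilon_Y+O(\nu A/h_*).
\]
By Lemma~\ref{lEnergy} and \eqref{eSwitch},
\[
\frac1{h_*}\int_D\gamma v_r\Upsilon_Y
=\frac{a^2}{h_*}\int_Dw\theta\cos^2(kz)\,\Upsilon_Y+O(A^{5/2}/\sigma).
\]
We integrate over $(0,t_*)$. The product $w\theta$ is nonnegative. So by
\eqref{eLower}, the region $1\le Y\le2$ contributes at least
$ca^2\sigma_*^{-2}$ to the main term. By \eqref{eUpper}, the region
$R\le Y\le R+1$ contributes at most $Ca^2e^{-R}\sigma_*^{-2}$ in absolute
value. Since $\sigma_*^{-2}$ is a fixed multiple of $h_*$,
\[
(\gamma(t_*),\Upsilon)\le
-h_*\bigl(ca^2-Ca^2e^{-R}-Ca^{5/2}-Ca\eps^2\bigr).
\]
Fix $R$ large, and then $a$ small. For small $\nu$ the right side is at most
$-ch_*$. By Lemma~\ref{lLaminar}, replacing $\bar\Gamma$ by $\Gamma^P$ changes
the left side by $O(h_*^2)$. The function $\Upsilon$ does not depend on $z$,
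and its $L^{p'}(D)$ norm is at most $Ch_*^{1/p'}$. H\"older's inequality gives
the second inequality in \eqref{eMean}. The first is Jensen's inequality.
\end{proof}

\section{Initial data independent of the viscosity}\label{sGeneric}

Now let $Z=\R$. A perturbation of the form \eqref{eData} is adapted to one
viscosity and one short time interval. It is exponentially small, so we can
add polynomially many of them to a given datum. If they are far apart, they
evolve independently. We need this only in the following weak form.

\begin{lemma}\label{lWeak}
Fix $\nu$ and $T$. Let $u^j$ and $u$ be solutions with
$u_0^j-U\rightharpoonup u_0-U$ weakly in $L^2(D)$. Then
$(u^j(t)-u(t),\Phi)\to0$ uniformly on $[0,T]$ for every $\Phi\in L^2(D)$.
\end{lemma}

\begin{proof}
The energy inequality bounds $u^j-\bar u$ in
$L^\infty(0,T;L^2)\cap L^2(0,T;H_0^1)$. The equation makes this sequence
equicontinuous in time for the weak topology of $L^2$. A subsequence therefore
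converges weakly in $L^2$ uniformly in time, and strongly in $L^2$ on bounded
subsets of $(0,T)\times D$. The limit corresponds to an axisymmetric weak
solution in the same class, with datum $u_0$. By uniqueness this solution is
$u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tGeneric}]
Let $c_1>0$ be a small absolute constant. Define $\mathcal O_n\subset X$ as
the set of $u_0-U$ for which there is a $\nu<1/n$ with the following property:
for every $t\in[1/n,n]$ there is an $\ell\in(0,h(t))$ such that
\[
\|u(t)-u^{[\ell]}(t)\|_{L^\infty}>c_1,\qquad\|u(t)-u^{[\ell]}(t)\|>n .
\]
For fixed $\nu$ and $\ell$, both norms are lower semicontinuous in $(u_0,t)$.
Since $[1/n,n]$ is compact, $\mathcal O_n$ is open. By Baire's theorem it
suffices to show that $\mathcal O_n$ is dense, and to take
$\mathcal G=\bigcap_n\mathcal O_n$.

Let $u_0-U\in X$. Apply Section~\ref{sNonlinear} with $T=n$ and $\nu$ small.
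We can cover $[1/n,n]$ by $O(\nu^{-1/4})$ intervals $[t_*-\tau,t_*]$ with
$t_*\in[1/n,n]$. For each interval, take $\lceil1/\nu\rceil$ copies of the
perturbation $r^{-1}(\Gamma_0-1)e_\vartheta$ given by \eqref{eData}. List all
these perturbations as $s_1,\dots,s_J$, where $J\le\nu^{-2}$. Let $I_i$,
$\ell_i$ and $\Xi_i$ be the interval, shift and test function attached to
$s_i$. For $\Lambda>0$ put
\[
u_0^\Lambda=u_0+\sum_{i=1}^Js_i^{[-i\Lambda]} .
\]
The $H^j$ norm of the sum is at most a power of $\nu^{-1}$ times
$\exp(-\frac45n^{-3/4}\nu^{-1/4})$, uniformly in $\Lambda$. So we can fix $\nu$
so small that the sum lies in any given neighborhood of $0$ in $X$.

Let $(v^\Lambda,\Gamma^\Lambda)$ be the solution with datum $u_0^\Lambda$. For
each $i$, the field $(u_0^\Lambda)^{[i\Lambda]}-U$ converges weakly to $s_i$ as
$\Lambda\to\infty$. By translation invariance, Lemma~\ref{lWeak} and
\eqref{eTest}, all sufficiently large $\Lambda$ satisfy
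\begin{equation}\label{eFar}
\bigl(\Gamma^\Lambda-(\Gamma^\Lambda)^{[\ell_i]},\,
\Xi_i^{[-i\Lambda]}\bigr)\ge c\qquad\text{for }t\in I_i,\quad1\le i\le J .
\end{equation}
Since $\|\Xi_i\|_{L^1}\le C$, this gives the required $L^\infty$ bound if $c_1$
is small enough.

For the $L^2$ bound, sum \eqref{eFar} over the $\lceil1/\nu\rceil$ indices
that belong to one interval. These indices share the same shift $\ell_i$, and
their test functions become orthogonal as $\Lambda\to\infty$. By
\eqref{eXiNorm}, for large $\Lambda$ and $t\in I_i$,
\[
\|\Gamma^\Lambda-(\Gamma^\Lambda)^{[\ell_i]}\|
\ge c\,\nu^{-1/2}(\nu/n)^{1/4}.
\]
This exceeds $n$ if $\nu$ was chosen small enough. Finally, $\ell_i<h(t)$ on
$I_i$. Thus $u_0^\Lambda-U\in\mathcal O_n$, and $\mathcal O_n$ is dense.
\end{proof}

\end{document}
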